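\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bfa}{\mathbf{A}}
\newcommand{\bfb}{\mathbf{B}}
\newcommand{\bfx}{\mathbf{X}}
\newcommand{\bfy}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\operatorname{Opt}}
\newcommand{\val}{\operatorname{Val}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\sdp}{\mathrm{SDP}}
\newcommand{\sa}{\mathrm{SA}}
\newcommand{\pvcsp}{\mathrm{PVCSP}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
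\newtheorem{example}{Example}

\title{The Weisfeiler-Leman hierarchy and semidefinite programming\\ in Promise Valued Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barto, Butti and Dalmau proved that a Promise Valued Constraint Satisfaction Problem (PVCSP) is invariant under the first level of the Weisfeiler-Leman hierarchy exactly when the linear program $\sa^1$ decides it. We determine what happens at all other levels. For every template, the second level gives the same problems as the first. For every finite-valued template, and more generally whenever one domain element is harmless to the hard constraints, invariance at any level $k\geq3$ is equivalent to being decided by the basic semidefinite program. So for these templates the hierarchy has just two distinct levels, and the upper one is not captured by any level of Sherali-Adams. The proof turns every integrality gap of the semidefinite program into a pair of indistinguishable instances. As a consequence, counting logic cannot approximate Max-Cut beyond the Goemans-Williamson ratio or Vertex Cover within a factor below two, and the definable Unique Games Conjecture holds for weighted games. No complexity assumption is used.
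\end{abstract}

\section{Introduction}

\paragraph{Invariance and relaxations.}
A PVCSP is given by a pair $(\bfa,\bfb)$ of valued structures. One must tell instances that have a cheap assignment in $\bfa$ from instances that have none even in $\bfb$. The framework contains exact optimization and constant-factor approximation of CSPs, as well as promise CSPs.

Barto, Butti and Dalmau \cite{BBD} asked when the answer depends only on what colour refinement sees of the instance, that is, on its class under the equivalence $\equiv_1$. Their main tool decomposes a solution of the linear program $\sa^1$ into a morphism, an $\equiv_1$-equivalence and an assignment \cite[Theorems 3 and 8]{BBD}. It implies that a PVCSP is closed under $\equiv_1$ if and only if $\sa^1$ decides it \cite[Theorem 9]{BBD}.

\paragraph{Higher levels.}
The same paper defines finer equivalences $\equiv_k$. Once $k$ is at least the arity of the signature, $\equiv_k$ is equivalence in $k$-variable counting logic. For graphs this is indistinguishability by the $(k-1)$-dimensional Weisfeiler-Leman algorithm. Feasibility of the $k$th Sherali-Adams level is closed under $\equiv_k$ \cite[Corollary 14]{BBD}. However, the decomposition of that level \cite[Theorem 13]{BBD} passes through structures of an auxiliary signature, and it does not tell us which problems are closed under $\equiv_k$.

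Semidefinite programs can be solved in fixed-point logic with counting \cite{DW,AF}, so one should expect more than linear programming to appear. For exact optimization of finite-valued CSPs it does not: by Dawar and Wang \cite{DW}, either the basic linear program suffices or no level of the hierarchy does.

\paragraph{Inapproximability in counting logic.}
For approximation, the known lower bounds concern individual problems. Atserias and Dawar \cite{AD} obtained optimal ones for 3XOR and 3SAT, and the factor $1.36$ for Vertex Cover. Tucker-Foltz \cite{TF} proved bounds for unique games and conjectured a definable version of the Unique Games Conjecture. Dawar and Moln\'ar \cite{DM} proved a definable version of the 2-to-2 theorem.

On the computational side, a recent preprint of OpenAI \cite{OAI} proves the Unique Games Conjecture. By Raghavendra's theorem \cite{Rag}, it is therefore NP-hard to beat the basic semidefinite program (SDP) for any Max-CSP. NP-hardness does not by itself produce indistinguishable instances, and closure under $\equiv_k$ is not a computational condition.

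\subsection{Contributions}

Call $\top\in A$ \emph{safe} if a tuple of finite cost in $\bfa$ keeps a finite cost when some of its entries are replaced by $\top$. In a finite-valued structure every element is safe. Vertex Cover and Independent Set, which have hard constraints, also have a safe element.

\paragraph{1. A decomposition of the basic SDP.}
Suppose that $\bfa$ has a safe element. For every instance $\bfx$ and every $k$ we construct $\bfy_1\equiv_k\bfy_2$ such that, up to an arbitrarily small error, $\bfy_1$ is at least as expensive in $\bfb$ as $\bfx$ is, while $\bfy_2$ is as cheap in $\bfa$ as the SDP value of $\bfx$ (Theorem~\ref{thm:decomp}).

\paragraph{2. Invariant PVCSPs at every level.}
We extend \cite[Theorem 9]{BBD} to the whole hierarchy (Theorems~\ref{thm:main} and~\ref{thm:two}):
\[
\pvcsp(\bfa,\bfb)\text{ is closed under }\equiv_k\iff
\begin{cases}
\sa^1\text{ decides it}, & k\leq2,\\
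\sdp\text{ decides it}, & k\geq3.
\end{cases}
\]
The first line holds for all templates. The second holds whenever $\bfa$ has a safe element, for arbitrary $\bfb$ and arbitrary arities.

We do not know whether the safe element can be dispensed with. In particular, we do not characterize the crisp promise CSPs that are closed under $\equiv_k$ for $k\geq3$. For them we prove that the SDP condition is sufficient, and that it is necessary in an approximate sense (Corollary~\ref{cor:crisp}).

\paragraph{3. Optimal lower bounds for counting logic.}
Known integrality gaps now yield indistinguishable instances with the optimal gaps for Max-Cut, Vertex Cover and unique games (Corollary~\ref{cor:gaps}).

\paragraph{Sources of the ideas.}
The games of Section~\ref{sec:games} are adapted from \cite{OAI}, which builds on the 2-to-2 theorem \cite{KMS}. From \cite{OAI} we take the nonlinear gadget (Lemma~\ref{lem:gadget}), the affine tables and their reduced forms, and the plan of the soundness proof. We run this construction on a locally satisfiable linear system and show that it respects the local symmetries, in the manner of \cite{CFI,AD}. The NP-hardness theorem cannot serve as a black box here, so we give a full soundness proof. It is shorter than the original because an exact splitting of the uniform distribution on linear forms replaces a comparison of nearby distributions. Section~\ref{sec:proof} combines Raghavendra's test \cite{Rag} with a device of Khot and Regev \cite{KR}; related tests for hard constraints appear in \cite{KMTV}.

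\paragraph{Paper organisation.}
Sections~\ref{sec:prelim} and~\ref{sec:relax} define the problems and their relaxations. Section~\ref{sec:main} states the decomposition theorem and derives the characterization. Section~\ref{sec:games} constructs the games, and Section~\ref{sec:proof} uses them to prove the decomposition theorem. Appendix~\ref{app} contains a proof of the gadget lemma, so that no result here depends on \cite{OAI} for its correctness.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$, and $\{\bx\}$ for the set of entries of a tuple $\bx$. The dual of a vector space $V$ is $V^*$.

\paragraph{Valued structures.}
We follow \cite{BBD}. A \emph{valued structure} $\bfa$ has a finite universe $A$ and a function $R^\bfa:A^{\operatorname{ar}(R)}\to\mathbb{Q}\cup\{\infty\}$ for each symbol $R$ of a finite signature. An \emph{instance} $\bfx$ is a valued structure whose values are finite and non-negative. Its \emph{constraints} are the expressions $C=R(\bx)$ of positive \emph{weight} $w_C=R^\bfx(\bx)$. For $h:X\to A$ put
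\[
\val(\bfx,\bfa,h)=\sum_{C=R(\bx)}w_C\,R^\bfa(h(\bx)),\qquad \opt(\bfx,\bfa)=\min_h\val(\bfx,\bfa,h).
\]

\paragraph{Promise Valued CSPs.}
A pair $(\bfa,\bfb)$ is a \emph{template} if $\opt(\bfx,\bfb)\leq\opt(\bfx,\bfa)$ for all instances $\bfx$. The problem $\pvcsp(\bfa,\bfb)$ is to distinguish $\opt(\bfx,\bfa)\leq\tau$ from $\opt(\bfx,\bfb)>\tau$. It is \emph{closed} under an equivalence $\equiv$ if $\bfx_1\equiv\bfx_2$ implies $\opt(\bfx_1,\bfb)\leq\opt(\bfx_2,\bfa)$. A relaxation $\mathrm L$ \emph{decides} it if $\opt(\bfx,\bfb)\leq\opt^{\mathrm L}(\bfx,\bfa)$ for all $\bfx$.

A \emph{truncation} of $\bfb$ replaces $\infty$ by a large rational. This does not increase any optimum. If $\tau<\opt(\bfx,\bfb)$, then the same inequality holds for some truncation of $\bfb$.

\section{Relaxations of isomorphism and homomorphism}\label{sec:relax}

\subsection{The Weisfeiler-Leman equivalences}

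We apply the relation $\equiv_k$ of \cite{BBD} to instances by treating each pair (symbol, positive weight) as a separate symbol, as is done there for $k=1$. Spelled out, the definition is as follows. The \emph{objects} of an instance are its constraints and its tuples of length at most $k$. For a tuple $\bi$ of at most $k$ positions, the \emph{$\bi$-projection} of an object is the tuple of its entries at those positions. Then $\bfx_1\equiv_k\bfx_2$ if the objects of both instances can be coloured so that:
\begin{itemize}
\item[(E1)] every colour occurs equally often in $\bfx_1$ and in $\bfx_2$;
\item[(E2)] the colour of an object determines its length, its pattern of equal entries, whether it is a constraint, and if so its symbol and weight;
\item[(E3)] the colour of an object determines the colour of each of its projections;
\item[(E4)] the number of objects of a given colour whose $\bi$-projection is $\bx$ depends only on the colour of $\bx$.
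\end{itemize}
Clearly $\equiv_{k+1}$ refines $\equiv_k$.

In a round of the \emph{bijective $k$-pebble game}, Spoiler lifts one of $k$ pairs of pebbles, Duplicator names a bijection $X_1\to X_2$, and Spoiler places the pair on an element and its image. Duplicator wins if the pebbled pairs always form a partial bijection that preserves all weights. If $k$ is at least the largest arity, she wins if and only if $\bfx_1\equiv_k\bfx_2$ \cite[Theorem 17]{BBD}.

\subsection{Linear and semidefinite programs}

A solution of $\sa^1(\bfx,\bfa)$ gives each constraint $C=R(\bx)$ a distribution $p_C$ on the maps $f:\{\bx\}\to A$ with $R^\bfa(f(\bx))<\infty$, so that the law of $f(x)$ is the same in all constraints containing $x$. Its value is $\sum_Cw_C\,\E_{f\sim p_C}R^\bfa(f(\bx))$.

A solution of the basic semidefinite program $\sdp(\bfx,\bfa)$ has, in addition, a unit vector $v_0$ and vectors $v_{x,a}$ ($x\in X$, $a\in A$) in a Euclidean space. They must satisfy $\sum_av_{x,a}=v_0$ for every $x$, and
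\[
\langle v_{x,a},v_{x',a'}\rangle=\Pr_{f\sim p_C}[f(x)=a,\ f(x')=a']\qquad\text{for all }C=R(\bx)\text{ and }x,x'\in\{\bx\}.
\]
The infima of the values are $\opt^{\sa^1}(\bfx,\bfa)$ and $\opt^{\sdp}(\bfx,\bfa)$. They are $\infty$ if there is no solution.

The next lemma uses the standard technique of averaging over a coherent algebra; see for instance \cite{MRV}.

\begin{lemma}\label{lem:sdp}
If $\bfx_1\equiv_3\bfx_2$, then $\opt^\sdp(\bfx_1,\bfa)\leq\opt(\bfx_2,\bfa)$ for every valued structure $\bfa$.
\end{lemma}

\begin{proof}
Fix a colouring as above and a map $h:X_2\to A$ of finite value. Let $\mathcal A_i$ consist of the real matrices indexed by $X_i\times A$ whose entry at $((u,a),(u',a'))$ depends only on $a$, $a'$ and the colour of $(u,u')$. By (E3) and (E4), the number of $w$ for which $(u,w)$ and $(w,u')$ have prescribed colours depends only on the colour of $(u,u')$. So $\mathcal A_1$ and $\mathcal A_2$ are unital algebras closed under transposition, and matching the colours gives an isomorphism $\mathcal A_2\to\mathcal A_1$ that respects transposition.

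Let $Q$ be the matrix with entries $\mathbf 1[h(u)=a,\ h(u')=a']$, which is positive semidefinite. Let $Q'$ be its orthogonal projection onto $\mathcal A_2$. The negative part $Q_-$ of $Q'$ is a polynomial in $Q'$, so it lies in $\mathcal A_2$. Hence $0\leq\langle Q,Q_-\rangle=\langle Q',Q_-\rangle=-\|Q_-\|^2$, and $Q'$ is positive semidefinite. Its square root lies in $\mathcal A_2$, so its image in $\mathcal A_1$ is positive semidefinite too. Let this image be the Gram matrix of vectors $v_{x,a}$.

Thus $\langle v_{x,a},v_{x',a'}\rangle$ is the probability that $h$ takes the values $(a,a')$ on a uniform pair of $\bfx_2$ with the colour of $(x,x')$. These probabilities sum to $1$ for all $x,x'$, so all the sums $\sum_av_{x,a}$ are the same unit vector.

For a constraint $C$ of $\bfx_1$, let $p_C$ be the law of $h$ on a uniform constraint of $\bfx_2$ with the colour of $C$. By (E3) and (E4), each projection of that constraint is uniform in its colour class. So we have a solution of $\sdp(\bfx_1,\bfa)$. By (E1) and (E2) its value is $\val(\bfx_2,\bfa,h)$.
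\end{proof}

\section{Weisfeiler-Leman invariant PVCSPs at higher levels}\label{sec:main}

\subsection{The decomposition theorem}

The following is our counterpart of \cite[Theorem 8]{BBD}. Its proof is deferred to Section~\ref{sec:proof}.

\begin{theorem}\label{thm:decomp}
Let $\bfa,\bfb$ be valued structures and $\bfx$ an instance, all of the same signature, and suppose that $\bfa$ has a safe element. Let $\tau_1<\opt(\bfx,\bfb)$ and $\tau_2>\opt^\sdp(\bfx,\bfa)$ be real numbers. Then for every $k\geq2$ there are instances $\bfy_1,\bfy_2$, with the same total weight as $\bfx$, such that
\begin{enumerate}
\item $\opt(\bfy_1,\bfb)>\tau_1$,
\item $\bfy_1\equiv_k\bfy_2$, and
\item $\opt(\bfy_2,\bfa)<\tau_2$.
\end{enumerate}
Moreover, $|Y_1|=|Y_2|\leq k^c$ for a constant $c$ that does not depend on $k$.
\end{theorem}

\subsection{Characterizing the invariant PVCSPs}

\begin{theorem}\label{thm:main}
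Let $(\bfa,\bfb)$ be a template in which $\bfa$ has a safe element, for instance one in which $\bfa$ is finite-valued. The following are equivalent:
\begin{enumerate}
\item $\pvcsp(\bfa,\bfb)$ is closed under $\equiv_k$ for some $k$;
\item $\pvcsp(\bfa,\bfb)$ is closed under $\equiv_k$ for every $k\geq3$;
\item $\sdp$ decides $\pvcsp(\bfa,\bfb)$.
\end{enumerate}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ hold for all templates.
\end{theorem}

\begin{proof}
$(3)\Rightarrow(2)$. If $\bfx_1\equiv_k\bfx_2$ with $k\geq3$, then $\opt(\bfx_1,\bfb)\leq\opt^\sdp(\bfx_1,\bfa)\leq\opt(\bfx_2,\bfa)$ by Lemma~\ref{lem:sdp}.

$(2)\Rightarrow(1)$ is trivial.

$(1)\Rightarrow(3)$. If (3) fails, there are $\bfx$ and $\tau$ with $\opt^\sdp(\bfx,\bfa)<\tau<\opt(\bfx,\bfb)$. Theorem~\ref{thm:decomp} with $\tau_1=\tau_2=\tau$ refutes closure under every $\equiv_k$.
\end{proof}

The remaining level behaves like the first one.

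\begin{theorem}\label{thm:two}
For every template $(\bfa,\bfb)$, the following are equivalent:
\begin{enumerate}
\item $\pvcsp(\bfa,\bfb)$ is closed under $\equiv_1$;
\item $\pvcsp(\bfa,\bfb)$ is closed under $\equiv_2$;
\item $\sa^1$ decides $\pvcsp(\bfa,\bfb)$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(3)\Rightarrow(1)$ is part of \cite[Theorem 9]{BBD}, and $(1)\Rightarrow(2)$ is trivial. Assume (2). Let $\sa^1(\bfx,\bfa)$ be feasible, and let $\tau<\opt(\bfx,\bfb')$ for a truncation $\bfb'$ of $\bfb$. It suffices to show that $\tau\leq\opt^{\sa^1}(\bfx,\bfa)$.

We first make the instance sparse. The new universe is $X\times[m]$. For each constraint $C=R(\bx)$, draw $Dm$ independent uniform maps $\varphi:\{\bx\}\to[m]$. For each of them add, with weight $w_C/(Dm)$, the constraint obtained from $C$ by replacing every $x$ with $(x,\varphi(x))$. A fixed assignment to $B$ has expected value at least $\opt(\bfx,\bfb')$. By Hoeffding's inequality and a union bound over the $|B|^{m|X|}$ assignments, for a large constant $D$ all values exceed $(\tau+\opt(\bfx,\bfb'))/2$ with probability tending to $1$ as $m\to\infty$.

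The expected number of pairs of drawn constraints that share two variables is $O(1)$. Deleting them removes weight $O(1/m)$, with probability at least $1/2$. For large $m$ we thus obtain an instance $\bfx'$ in which distinct constraints share at most one variable and $\opt(\bfx',\bfb)>\tau$. Copying an optimal solution shows that $\opt^{\sa^1}(\bfx',\bfa)\leq\opt^{\sa^1}(\bfx,\bfa)+O(1/m)$.

An \emph{$n$-fold lift} of $\bfx'$ has universe $X'\times[n]$. It replaces each constraint $C$ by $n$ disjoint constraints of weight $w_C/n$ that lie over $C$. The proof of \cite[Theorem 8]{BBD} gives two $n$-fold lifts $\bfy_1,\bfy_2$ of $\bfx'$, where $\bfy_1$ consists of $n$ disjoint copies and $\opt(\bfy_2,\bfa)\leq\opt^{\sa^1}(\bfx',\bfa)$.

Colour every object by its image in $\bfx'$. For a pair, record also whether its entries are equal, distinct and in a common constraint, or neither. Suppose that $x\neq x'$ lie in a constraint of $\bfx'$. That constraint is unique, so every element over $x$ shares a constraint with exactly one element over $x'$, and it shares exactly one. Conditions (E1)--(E4) follow, and so $\bfy_1\equiv_2\bfy_2$. Therefore
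\[
\tau<\opt(\bfx',\bfb)=\opt(\bfy_1,\bfb)\leq\opt(\bfy_2,\bfa)\leq\opt^{\sa^1}(\bfx,\bfa)+O(1/m).\qedhere
\]
\end{proof}

\begin{example}
Let $\alpha_{\mathrm{GW}}\approx0.878$ be the Goemans-Williamson ratio, and take a rational $\alpha$ with $1/2<\alpha<\alpha_{\mathrm{GW}}$. Let $A=B=\{0,1\}$. Give equal pairs cost $0$, and give unequal pairs cost $-1$ in $\bfa$ and $-1/\alpha$ in $\bfb$. By \cite{GW}, $\sdp$ decides this PVCSP, so it is closed under $\equiv_3$. By \cite{CMM}, no constant level of Sherali-Adams decides it. So the two classes above are different, and \cite[Theorem 9]{BBD} does not extend with $\sa^k$ in place of $\sa^1$.
\end{example}

\subsection{Inapproximability in counting logic}

\begin{corollary}\label{cor:gaps}
For every $\varepsilon>0$ and every $k$ there are $\equiv_k$-equivalent pairs of
\begin{enumerate}
\item edge-weighted graphs whose maximum cuts have ratio at most $\alpha_{\mathrm{GW}}+\varepsilon$;
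\item unweighted graphs whose minimum vertex covers have ratio at least $2-\varepsilon$;
\item weighted unique games, over an alphabet depending only on $\varepsilon$, of values at most $\varepsilon$ and at least $1-\varepsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:decomp}, with $\bfa=\bfb$, to the integrality gap instances of \cite{FS}, \cite{KG} and \cite{KV} respectively. The vector solutions given there yield solutions of $\sdp$ of the same value. In (2) the safe element is ``in the cover''. To remove the weights there, replace each vertex by a number of twins proportional to its weight. This rescales both optima equally and preserves Duplicator's winning strategy.
\end{proof}

Every sentence of fixed-point logic with counting is invariant under some $\equiv_k$, so none of them separates these gaps. Item (3) is the conjecture of \cite{TF} for weighted games.

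For crisp structures, let $\sdp$ \emph{accept} $\bfx$ if it is feasible when forbidden tuples of $\bfa$ have cost $\infty$. The next statement is an unconditional analogue of a hardness result in \cite{BGS}.

\begin{corollary}\label{cor:crisp}
Let $\bfa,\bfb$ be crisp structures, and suppose that $\sdp$ accepts some $\bfx$ that has no homomorphism to $\bfb$. Then there is $\delta>0$ such that, for all $\varepsilon>0$ and $k$, there are instances $\bfy_1\equiv_k\bfy_2$ of total weight $1$ with the following properties. Every map $Y_1\to B$ violates constraints of weight more than $\delta$, and some map $Y_2\to A$ violates constraints of weight less than $\varepsilon$.
\end{corollary}

\begin{proof}
Give forbidden tuples cost $1$ and the others cost $0$. Give the $n$ constraints of $\bfx$ weight $1/n$. Apply Theorem~\ref{thm:decomp} with $\tau_1=\delta=1/(2n)$ and $\tau_2=\varepsilon$.
\end{proof}

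Achieving $\varepsilon=0$ here would extend Theorem~\ref{thm:main} to crisp templates. We leave this open.

\section{Indistinguishable unique games}\label{sec:games}

\subsection{Ingredients}

All vector spaces in this section are finite and over $\F_2$. We use four known results. In the first, a \emph{system} is a non-empty multiset of equations over $\F_2$, each prescribing the sum of three distinct variables.

\begin{theorem}[{\cite[Section 3]{AD}}]\label{thm:xor}
For every $L\geq3$ there is a system with $O(L)$ equations such that every assignment violates at least a third of the equations, and yet there is a non-empty family $\mathcal H$ of partial assignments with these properties:
\begin{itemize}
\item $\mathcal H$ is closed under restriction;
\item every $s\in\mathcal H$ satisfies all equations whose variables lie in $\dom s$;
\item if $s\in\mathcal H$ and $|\dom s|<L$, then $s$ can be extended within $\mathcal H$ to any further variable.
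\end{itemize}
\end{theorem}

Equations on the same three variables then have the same right-hand side, so we identify an equation $e$ with its set of variables.

In the \emph{equation-variable game}, one prover receives a uniform equation $e$ and returns a solution of it. The other receives a uniform $u\in e$ and returns a bit. They win if they agree on $u$. For the systems above they win with probability at most $8/9$.

\begin{theorem}[Parallel repetition \cite{Raz}]\label{thm:raz}
There is an absolute constant $\omega<1$ such that, for every system as in Theorem~\ref{thm:xor}, the provers win $n$ parallel copies of this game with probability at most $\omega^n$.
\end{theorem}

A \emph{$D$-restriction} of $K\otimes W$ is a coset of $K'\otimes W'$, where $K'\leq K$ and $W'\leq W$ have codimensions adding up to at most $D$.

\begin{theorem}[{\cite{KMS}; in this form, \cite[Theorem 1.6]{EKL}}]\label{thm:kms}
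For every $\eta>0$ there are $D\in\mathbb N$ and $\alpha>0$ with the following property. Let $\mathcal S\subseteq K\otimes W$ have density at most $\alpha$ in every $D$-restriction. If $M$ is uniform in $\mathcal S$ and $\Delta$ is uniform among the tensors of rank one, then $\Pr[M+\Delta\in\mathcal S]\leq\eta$.
\end{theorem}

A \emph{gadget} consists of spaces $K\leq V$, a distribution $\nu$ on $V$, and a map $\Phi:V\to K$ with $\Phi(v+\kappa)=\Phi(v)+\kappa$ for all $\kappa\in K$. Its \emph{error} is $\Pr[\Phi(v+a)\neq\Phi(v)]$, for independent uniform $v\in V$ and $a\sim\nu$. A subspace $G\leq V^*$ \emph{detects} $a$ if some member of $G$ is nonzero at $a$.

\begin{lemma}[{\cite[Lemma 2.1]{OAI}; see Appendix~\ref{app}}]\label{lem:gadget}
For every $p>0$ there is $\rho$ such that there are gadgets with $\dim K$ arbitrarily large, with error at most $p$, and in which every $G\leq V^*$ with $\dim(G|_K)\geq\rho$ detects $a\sim\nu$ with probability at least $1/8$.
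\end{lemma}

\subsection{The construction}

Fix a gadget and positive integers $m,t,N$. Let system $1$ be given by Theorem~\ref{thm:xor}, and let system $2$ be obtained from it by setting all right-hand sides to $0$. Everything below is defined for both $i=1$ and $i=2$.

A \emph{window} is an $N$-tuple $U$, each entry of which is an equation, a single variable, or the empty set. Let $\Sol_i(U)$ be the product, over the $N$ positions, of the sets of assignments to the entry at that position. At an equation we allow only its four solutions in system $i$. Positions are independent, even if they share variables.

Suppose that all entries of $U$ are equations. Let $W_U$ be the space of affine functions $\Sol_i(U)\to\F_2$, of dimension $2N+1$. Then $V\otimes W_U$ is the space of affine maps $M:\Sol_i(U)\to V$.

At each position, the linear part of $M$ has rank $0$, $1$ or $2$. The three nonzero linear forms on the plane of an equation are given by its three variables. So if the rank is $1$, then $M$ depends on that position through exactly one variable. Replace the equation by this variable if the rank is $1$, and by the empty set if the rank is $0$. The resulting window, together with the affine map that $M$ induces on it, is the \emph{table} of $M$. Different pairs $(U,M)$ may have the same table. The \emph{support} of a table is the set of variables occurring in its window.

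Let $P_i$ be the set of tables. The group $K$ acts freely on it by adding constants. A \emph{labelling} is a map $F:P_i\to K$ with $F(M+\kappa)=F(M)+\kappa$. We apply labellings to affine maps through their tables.

A random \emph{block} $\beta\in P_i^t$ is generated as follows. Choose $N$ independent uniform equations, forming $U$, and a uniform $M\in V\otimes W_U$. For $l\in[t]$, let $\beta[l]$ be the table of
\[
M+\sum_{j=1}^m a_{lj}\otimes\ell_{lj},
\]
where all the $a_{lj}\sim\nu$ and the uniform $\ell_{lj}\in W_U$ are independent. Let $\mathcal D_i$ be the law of $\beta$, and $\pi_i$ the law of $\beta[1]$. The law $\mathcal D_i$ is invariant under permuting the entries and under adding one $\kappa\in K$ to all of them. The support of a block is the union of the supports of its entries, and it has at most $3N$ elements.

Let $s\in\mathcal H$, and let $M\in P_1$ have support in $\dom s$. Adding $s$ at every position is an affine bijection from $\Sol_2$ to $\Sol_1$ of the window of $M$. So $M^s(\xi)=M(\xi+s)$ defines a table in $P_2$. The map $M\mapsto M^s$ is a bijection between the tables of $P_1$ and of $P_2$ with support in $\dom s$. It preserves windows and commutes with the action of $K$. We apply it to blocks entrywise.

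\begin{lemma}\label{lem:shift}
Let $s\in\mathcal H$ with $|\dom s|\leq L-3N$. Then $\mathcal D_1(\beta)=\mathcal D_2(\beta^s)$ and $\pi_1(M)=\pi_2(M^s)$ for all $\beta\in P_1^t$ and $M\in P_1$ with support in $\dom s$.
\end{lemma}

\begin{proof}
Condition on $U$, and extend $s$ to some $s'\in\mathcal H$ defined on all variables of $U$. Composition with $\xi\mapsto\xi+s'$ carries uniform affine maps on $\Sol_1(U)$ to uniform affine maps on $\Sol_2(U)$, and it commutes with passing to tables. So it carries the experiment for system $1$ to the experiment for system $2$. On tables it is injective, and on those supported in $\dom s$ it equals $M\mapsto M^s$. Thus the conditional probabilities agree for every $U$.
\end{proof}

\begin{proposition}\label{prop:game}
For all $\gamma,\delta\in(0,1)$ and $t\geq2$, one can choose the gadget, $m$ and $N$, independently of $L$, so that:
\begin{enumerate}
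\item some labelling of $P_2$ is constant on the entries of $\beta\sim\mathcal D_2$ with probability at least $1-\gamma$;
\item every labelling $F$ of $P_1$ satisfies $\Pr_{\beta\sim\mathcal D_1}[F(\beta[1])=F(\beta[2])]\leq\delta$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:game}}

Fix a labelling $F$ of $P_1$, and put $f_z=(-1)^{z\circ F}$ for $z\in K^*$. Throughout, $U$ is a tuple of $N$ independent uniform equations, and $M\in V\otimes W_U$ and $\ell\in W_U$ are uniform. Define
\[
\Theta(U,M)=\sum_{\substack{\kappa\in K,\ z\in K^*\\ z(\kappa)=1}}\ \max_{\xi\in W_U^*}\Bigl|\E_\ell\,f_z(M+\kappa\otimes\ell)(-1)^{\xi(\ell)}\Bigr|.
\]
The unsatisfiability of system $1$ is used only in the next lemma.

\begin{lemma}\label{lem:flat}
$\E\,\Theta\leq|K|^2\bigl(1-2(1-\sqrt\omega)/|V|^2\bigr)^N$.
\end{lemma}

\begin{proof}
We bound the summand of a fixed pair $(\kappa,z)$. Write $V=V'\oplus\langle\kappa\rangle$. The summand depends only on $U$ and on the component $M'\in V'\otimes W_U$ of $M$. Replacing $\ell$ by $\ell+1$ changes the sign of $f_z(M'+\kappa\otimes\ell)$, so only functionals with $\xi(1)=1$ matter. These are the evaluations at the points of $\Sol_1(U)$. Hence we can choose a point $\xi=(\xi_1,\dots,\xi_N)\in\Sol_1(U)$ and a sign $\epsilon$, both functions of $(U,M')$, so that the expectation of the summand is
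\begin{equation}\label{eq:corr}
\E\bigl[\epsilon\,f_z(M'+\kappa\otimes\ell)(-1)^{\ell(\xi)}\bigr].
\end{equation}

Let $U=(e_1,\dots,e_N)$. Write $M'$ as a constant plus $\sum_jM'_j$, where $M'_j$ depends only on position $j$. We take $M'_j$ from a fixed set of representatives modulo constants that contains $0$. These terms are independent and uniform, and $\Pr[M'_j=0]=4/|V|^2$ whatever $e_j$ is.

Similarly, $\ell$ is a uniform constant plus $\sum_j\ell_j$, where $\ell_j$ is uniform among $0$ and the three variables of $e_j$. We generate $\ell_j$ as follows. Pick a uniform $u_j\in e_j$ and toss a fair coin. On tails put $\ell_j=u_j$. On heads put $\ell_j=c_ju_j$, with a uniform bit $c_j$. Each of the four outcomes has probability $1/4$, as required.

Let $J$ be the set of positions where $M'_j=0$ and the coin shows heads. Condition on $J$, on the two constants, and on all data at positions outside $J$. Then the pairs $(e_j,u_j)$, $j\in J$, are independent questions of the equation-variable game, and $c\in\F_2^J$ is uniform and independent of them. The point $\xi$ and the sign $\epsilon$ are functions of $e_J=(e_j)_{j\in J}$.

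The \emph{table} of $M'+\kappa\otimes\ell$ is determined by $u_J$ and $c$, since at a position $j\in J$ this map is $c_j\kappa\otimes u_j$. So $f_z(M'+\kappa\otimes\ell)=\varphi_{u_J}(c)$ for some functions $\varphi_{u_J}:\F_2^J\to\{\pm1\}$. Averaging over $c$ and using Cauchy-Schwarz, the conditional value of \eqref{eq:corr} is at most
\[
\Bigl(\E\,\widehat{\varphi_{u_J}}\bigl((\xi_j(u_j))_{j\in J}\bigr)^2\Bigr)^{1/2}.
\]
Let the first prover answer $(\xi_j)_{j\in J}$, and let the second answer $y\in\F_2^J$ with probability $\widehat{\varphi_{u_J}}(y)^2$. The expectation in parentheses is their probability of winning, so it is at most $\omega^{|J|}$ by Theorem~\ref{thm:raz}. Finally, the positions belong to $J$ independently, each with probability $2/|V|^2$. Averaging $\omega^{|J|/2}$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:rankone}
Let $\eta>0$. If $d=\dim K$ is large enough in terms of $\eta$, and $N$ is large enough in terms of $\eta$ and $\dim V$, then for uniform $\kappa\in K$,
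\[
\Pr[F(M)=F(M+\kappa\otimes\ell)]\leq4\eta .
\]
\end{lemma}

\begin{proof}
Take $D$ and $\alpha$ from Theorem~\ref{thm:kms}. Let $d$ satisfy $2^{D-d}\leq\alpha/2$ and $2^{-d}\leq\eta$. Call $(U,M)$ \emph{exceptional} if, for some $K'\leq K$, the mean of $\Theta$ on $M+K'\otimes W_U$ exceeds $\theta_0=\alpha2^{-D-dD-1}$. By Markov's inequality this happens with probability at most $2^{d^2}\E\,\Theta/\theta_0$. By Lemma~\ref{lem:flat}, that is at most $\eta/2$ for large $N$.

Fix $U$ and a coset of $K\otimes W_U$ in $V\otimes W_U$. For $y\in K$, let $\mathcal S_y$ be the set of non-exceptional points of this coset with label $y$. We check that $\mathcal S_y$ satisfies the hypothesis of Theorem~\ref{thm:kms}.

Consider a $D$-restriction $\mathcal R=M_0+K'\otimes W'$ with $M_0\in\mathcal S_y$. The density of the label $y$ in $\mathcal R$ is $\E_z(-1)^{z(y)}\E_{\mathcal R}f_z$. The characters $z$ that vanish on $K'$ contribute at most $2^{D-d}\leq\alpha/2$. For any other $z$, take $\kappa'\in K'$ with $z(\kappa')=1$. The mean of $\ell\mapsto f_z(M+\kappa'\otimes\ell)$ over $W'$ is a sum of at most $2^D$ Fourier coefficients, so its absolute value is at most $2^D\Theta(U,M)$. The set $\mathcal R$ is invariant under adding $\kappa'\otimes W'$, and it has density at least $2^{-dD}$ in $M_0+K'\otimes W_U$. Since $M_0$ is not exceptional,
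\[
|\E_{\mathcal R}f_z|\leq2^D\,\E_{\mathcal R}\Theta\leq2^{D+dD}\theta_0=\alpha/2 .
\]
So $\mathcal S_y$ has density at most $\alpha$ in $\mathcal R$.

The tensor $\kappa\otimes\ell$ is zero with probability at most $2^{-d}+2^{-2N-1}\leq2\eta$, and otherwise it is uniform of rank one. One of $M$ and $M+\kappa\otimes\ell$ is exceptional with probability at most $\eta$. Summing Theorem~\ref{thm:kms} over $y$, the remaining cases of equal labels have probability at most $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:game}]
Choose $m$ with $(7/8)^{2m}\leq\delta/2$. Let $\rho$ be given by Lemma~\ref{lem:gadget} for $p=\gamma/(tm)$, and put $\eta=\delta2^{-\rho-3}$. Then choose the gadget, and after it $N$, so that Lemma~\ref{lem:rankone} applies.

(1) The zero assignment solves system $2$, so $M\mapsto\Phi(M(0))$ is a labelling of $P_2$. A block is generated by $tm$ steps. Each step adds either $0$ or a fresh sample of $\nu$ to a uniformly distributed value at the point $0$. So each step changes the label with probability at most $p$.

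(2) Fix $U$. The characters of $V\otimes W_U$ are indexed by the linear maps $S:V\to W_U^*$, through $\chi_S(a\otimes\ell)=(-1)^{(Sa)(\ell)}$. If $\Delta$ is independent of $M$, then
\[
\Pr[F(M)=F(M+\Delta)]=\E_z\sum_S\widehat{f_z}(S)^2\,\E\chi_S(\Delta).
\]
Note that $\E_\ell\chi_S(a\otimes\ell)=\mathbf 1[Sa=0]$. For $\Delta=\kappa\otimes\ell$, the multiplier $\E\chi_S(\Delta)$ is therefore $2^{-\operatorname{rank}(S|_K)}$.

The maps underlying $\beta[1]$ and $\beta[2]$ differ by $2m$ independent steps, and the first map is uniform and independent of these steps. Here the multiplier is $\Pr_{a\sim\nu}[Sa=0]^{2m}$. Lemma~\ref{lem:gadget} gives
\[
\Pr_{a\sim\nu}[Sa=0]^{2m}\leq(7/8)^{2m}+2^\rho\,2^{-\operatorname{rank}(S|_K)},
\]
since the last term is at least $1$ when the rank is below $\rho$. Now use Parseval's identity, average over $U$, and apply Lemma~\ref{lem:rankone}. We get $\Pr[F(\beta[1])=F(\beta[2])]\leq\delta/2+2^\rho\cdot4\eta=\delta$.
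\end{proof}

\section{Proof of Theorem~\ref{thm:decomp}}\label{sec:proof}

\subsection{The invariance principle}

Let $(\Omega,\mu)$ be a finite probability space with full support, let $K$ be a finite set, and let $H:\Omega^K\to\mathbb R$. The \emph{influence} $\Inf_j(H)$ is the expected variance of $H$ in coordinate $j$, the other coordinates being fixed. It is convex in $H$. If $H=\sum_{I\subseteq K}H^I$ is the Efron-Stein decomposition, then $\Inf_j(H)=\sum_{I\ni j}\|H^I\|^2$.

For $j\in K$, let $(Z_{j,o})_{o\in\Omega}$ be independent Gaussian vectors with the same mean and covariance as the indicator vector of a $\mu$-random point. Put $\widetilde H=\sum_{g\in\Omega^K}H(g)\prod_jZ_{j,g(j)}$.

\begin{theorem}[{\cite{MOO}; in this form, \cite[Section 3]{IM}}]\label{thm:inv}
Given $(\Omega,\mu)$, numbers $\gamma,\varepsilon\in(0,1)$ and a Lipschitz function $\Psi:\mathbb R^n\to\mathbb R$, there is $\zeta>0$ such that the following holds for every $K$. Suppose that each of $H_1,\dots,H_n:\Omega^K\to[0,1]$ has all influences at most $\zeta$ and satisfies
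\begin{equation}\label{eq:tail}
\sum_{|I|>s}\|H^I\|^2\leq(1-\gamma)^s\quad\text{for all }s\geq0.
\end{equation}
Then $|\E\Psi(H_1,\dots,H_n)-\E\Psi(\widetilde H_1,\dots,\widetilde H_n)|\leq\varepsilon$.
\end{theorem}

\subsection{The two instances}

We may assume that $X$ is non-empty, that every variable lies in a constraint, and that $k$ is at least the largest arity. After truncating, we may assume that $\bfb$ is finite-valued. Let $\top$ be a safe element of $\bfa$. Fix a solution $(p_C),(v_{x,a})$ of $\sdp(\bfx,\bfa)$ of value less than $\tau_2$, and let $\mu_x(a)=\|v_{x,a}\|^2$ be its marginals. Constants in $O(\cdot)$ depend only on $\bfx,\bfa,\bfb$.

The parameters are chosen in the following order.
\begin{itemize}
\item Choose $\gamma,\varepsilon>0$ sufficiently small.
\item Choose $\zeta$ by Theorem~\ref{thm:inv}, for the spaces $(\operatorname{supp}p_C,p_C)$ and the finitely many functions $\Psi_\varphi$ defined in Section~\ref{sec:opt1}.
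\item Put $\lambda=2|X||B|/(\gamma\zeta)$, and choose $t,\delta$ with $(2/\zeta)\sqrt{\lambda(1/t+\delta)}\leq\varepsilon$.
\item Choose the gadget, $m$ and $N$ by Proposition~\ref{prop:game}.
\item Take the system of Theorem~\ref{thm:xor} for $L=3N(k+1)$.
\end{itemize}
Only the last choice depends on $k$.

For $i=1,2$, the group $K$ acts on $X\times\operatorname{supp}\mathcal D_i\times A^K$ by
\[
(x,\beta,g)\mapsto(x,\beta+\kappa,g(\cdot+\kappa)).
\]
The universe $Y_i$ is the set of orbits $[x,\beta,g]$. There are $O(k)$ equations, so $|Y_i|\leq k^c$ for a suitable constant $c$.

An \emph{anchored block} is a pair $(\beta,M)$, where $\beta\sim\mathcal D_i$ and $M$ is the entry of $\beta$ at a uniform position. Thus $M\sim\pi_i$ and
\begin{equation}\label{eq:cond}
\Pr[\beta\mid M]=\frac{\mathcal D_i(\beta)\,|\{l:\beta[l]=M\}|}{t\,\pi_i(M)}.
\end{equation}
For a constraint $C=R(\bx)$ of $\bfx$, generate a random tuple over $Y_i$ as follows.
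\begin{enumerate}
\item Choose $M\sim\pi_i$. For each $x\in\{\bx\}$, independently choose $\beta_x$ according to \eqref{eq:cond}.
\item For each $j\in K$, independently choose $f_j\sim p_C$.
\item For each $x\in\{\bx\}$ and $j\in K$, independently let $g_x(j)$ be $f_j(x)$ with probability $1-\gamma$ and $\top$ with probability $\gamma$.
\item Replace each entry $x$ of $\bx$ by $[x,\beta_x,g_x]$.
\end{enumerate}
A variable that is repeated in $\bx$ is thus sampled only once. Let $R^{\bfy_i}(\mathbf y)$ be the sum, over the constraints $C=R(\bx)$, of $w_C$ times the probability of generating $\mathbf y$. The total weight is that of $\bfx$.

These weights may be irrational. After proving (1)--(3), we replace each positive weight by a close positive rational, treating equal weights alike, and rescale to restore the total weight. This preserves the equivalence and the two strict inequalities.

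\subsection{The instances are equivalent}

The support of $y=[x,\beta,g]$ is that of $\beta$. Let $s\in\mathcal H$ with $|\dom s|\leq3Nk$. By Lemma~\ref{lem:shift}, the map $y\mapsto y^s=[x,\beta^s,g]$ is a support-preserving bijection between the elements of $Y_1$ and of $Y_2$ with support in $\dom s$.

This map preserves the weight of every tuple of such elements. Indeed, that weight is a sum, over constraints $C$ and representatives $(x,\beta_x,g_x)$, of the terms
\[
w_C\,\Pr[(g_x)_x]\,\sum_M\pi_i(M)\prod_{x\in\{\bx\}}\Pr[\beta_x\mid M].
\]
Only common entries $M$ of the blocks $\beta_x$ contribute, and their supports lie in $\dom s$. By Lemma~\ref{lem:shift} and \eqref{eq:cond}, every factor is preserved.

Duplicator maintains some $s\in\mathcal H$ whose domain is the union of the supports of the pebbled elements, and such that every pebbled pair has the form $(y,y^s)$. When a pair is lifted, she restricts $s$ accordingly. For each set $T$ of at most $3N$ variables she fixes an extension $s_T\in\mathcal H$ of $s$ to $\dom s\cup T$. She plays the bijection that sends each $y$ of support $T$ to $y^{s_T}$. Whichever element Spoiler picks, the corresponding $s_T$ restores the invariant. So she wins, and $\bfy_1\equiv_k\bfy_2$.

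\subsection{The optimum of the second instance}

Let $F$ be the labelling of $P_2$ from Proposition~\ref{prop:game}(1). Put $h([x,\beta,g])=g(j)$ if all entries of $\beta$ have the same label $j$, and $h([x,\beta,g])=\top$ otherwise. This does not depend on the representative.

Consider the random tuple of a constraint $C=R(\bx)$, and let $j=F(M)$. Since $M$ is an entry of every $\beta_x$, the value of $h$ at $[x,\beta_x,g_x]$ is always $f_j(x)$ or $\top$. As $\top$ is safe, the cost of the tuple is always finite. With probability at least $1-2\gamma|\{\bx\}|$, all these values equal $f_j(x)$. Also $f_j\sim p_C$, because step 2 is independent of $M$. So $\val(\bfy_2,\bfa,h)$ exceeds the value of the SDP solution by at most $O(\gamma)$. For small $\gamma$ it is less than $\tau_2$.

\subsection{The optimum of the first instance}\label{sec:opt1}

Let $h:Y_1\to B$ be arbitrary. For $x\in X$, a block $\beta$ and $b\in B$, define a function on $(\operatorname{supp}\mu_x,\mu_x)^K$ by
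\[
H_{x,\beta,b}(g)=\Pr\bigl[h([x,\beta,g'])=b\bigr],
\]
where $g'$ is obtained from $g$ by independently changing each entry to $\top$ with probability $\gamma$. For $M\in\operatorname{supp}\pi_1$, let $H_{x,M,b}=\E[H_{x,\beta,b}\mid M]$.

\paragraph{Smoothness.}
Let $\mu'_x$ be the law of an entry of $g'$. Consider the operator from $L^2(\mu'_x)$ to $L^2(\mu_x)$ given by $T\psi(a)=(1-\gamma)\psi(a)+\gamma\psi(\top)$. It fixes constants and preserves means, and
\[
\Var_{\mu_x}(T\psi)=(1-\gamma)^2\Var_{\mu_x}(\psi)\leq(1-\gamma)\Var_{\mu'_x}(\psi).
\]
So $T^{\otimes K}$ maps the Efron-Stein component indexed by $I$ to the one indexed by $I$, and multiplies its squared norm by at most $(1-\gamma)^{|I|}$. Each of our functions is $T^{\otimes K}$ applied to a $[0,1]$-valued function. Hence it satisfies \eqref{eq:tail}, and its influences sum to at most $\max_ss(1-\gamma)^s\leq1/\gamma$.

\paragraph{Few tables have an influential coordinate.}
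Call $M$ \emph{bad} if $\Inf_j(H_{x,M,b})>\zeta$ for some $x,b,j$. The definition of $Y_1$ and the $K$-invariance of $\mathcal D_1$ give
\[
\Inf_{j+\kappa}(H_{x,M+\kappa,b})=\Inf_j(H_{x,M,b}).
\]
By making one choice in each orbit, we obtain a labelling $F$ of $P_1$ that gives every bad $M$ such a coordinate $j$.

Let $\Lambda(\beta)$ be the set of $j$ such that $\Inf_j(H_{x,\beta,b})\geq\zeta/2$ for some $x,b$. Then $|\Lambda(\beta)|\leq\lambda$. Influences are convex and at most $1$, so for bad $M$ we have $\Pr[F(M)\in\Lambda(\beta)\mid M]\geq\zeta/2$.

Let $q_j(\beta)$ be the fraction of entries of $\beta$ with label $j$. Proposition~\ref{prop:game}(2) gives $\E\sum_jq_j(\beta)^2\leq1/t+\delta$. By Cauchy-Schwarz,
\[
\frac\zeta2\Pr[M\text{ is bad}]\leq\Pr[F(M)\in\Lambda(\beta)]=\E\sum_{j\in\Lambda(\beta)}q_j(\beta)\leq\sqrt{\lambda(1/t+\delta)}.
\]
Hence $M$ is bad with probability at most $\varepsilon$.

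\paragraph{Rounding.}
Fix a table $M$ that is not bad. Let $G_j$, $j\in K$, be independent standard Gaussian vectors in $v_0^\perp$, and put
\[
Z_{j,x,a}=\langle v_{x,a},v_0+G_j\rangle,\qquad \widetilde H_{x,b}=\sum_gH_{x,M,b}(g)\prod_jZ_{j,x,g(j)}.
\]
Let $\operatorname{pr}$ be the nearest-point map from $\mathbb R^B$ onto the probability simplex. Given the vectors $G_j$, assign to each $x\in X$ independently a value drawn from $\operatorname{pr}((\widetilde H_{x,b})_b)$. This is a random map $X\to B$, so its expected value is at least $\opt(\bfx,\bfb)$.

Fix a constraint $C=R(\bx)$ and a map $\varphi:\{\bx\}\to B$. Consider the Lipschitz function $\Psi_\varphi(y)=\prod_{x\in\{\bx\}}\operatorname{pr}(y_x)[\varphi(x)]$ on $(\mathbb R^B)^{\{\bx\}}$. The random map above agrees with $\varphi$ with probability $\E\Psi_\varphi((\widetilde H_{x,b})_{x,b})$. On the other hand, given $M$, the map $h$ labels the random tuple of $C$ according to $\varphi$ with probability
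\[
\E_{(f_j)\sim p_C^K}\ \Psi_\varphi\Bigl(\bigl(H_{x,M,b}((f_j(x))_j)\bigr)_{x,b}\Bigr).
\]
Regarding $H_{x,M,b}$ as a function of $(f_j)_j$ changes neither its influences nor \eqref{eq:tail}. By the constraints of the SDP, the variables $Z_{j,x,a}$ with $x\in\{\bx\}$ have the same means and covariances as the indicators $\mathbf 1[f_j(x)=a]$. So the $\widetilde H_{x,b}$ have the joint law of the Gaussian versions in Theorem~\ref{thm:inv}, and the two probabilities differ by at most $\varepsilon$.

Sum over $\varphi$ and $C$, and average over $M$. The bad tables contribute an error $O(\varepsilon)$, because $\bfb$ is finite-valued. We obtain
\[
\val(\bfy_1,\bfb,h)\geq\opt(\bfx,\bfb)-O(\varepsilon),
\]
which exceeds $\tau_1$ for small $\varepsilon$. This completes the proof of Theorem~\ref{thm:decomp}.\qed

\appendix
\section{The gadget}\label{app}

We prove Lemma~\ref{lem:gadget}. The quadratic map, the recursion and the harmonic potential are those of \cite[Section 2]{OAI}, and we claim no novelty for the lemma.

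Let $q$ be a large power of $2$, and let $K=\F_q^3$, viewed as a space over $\F_2$. Identify $K^*$ with $K$ through the pairing $\Tr(z\cdot y)$. Put $\theta=1/(q^2+q+1)$, the reciprocal of the number of $\F_q$-lines in $K$. Put $h_j=\sum_{l=1}^j1/l$, with $h_0=0$.

\paragraph{Composition.}
Let $E\geq K$ be a space, and let $c:E\to K$ commute with translations by $K$. Let $J_i:K\to E$, $i\in I$, be linear maps whose images span $E$. From a gadget $(V,\nu,\Phi)$ we build a new one as follows.

Let $V'$ be the quotient of $V^I$ by $\{\kappa\in K^I:\sum_iJ_i\kappa_i=0\}$. Identify the image of $K^I$ in $V'$ with $E$, through $\sum_iJ_i$. The $i$th coordinate map $\iota_i:V\to V'$ then restricts to $J_i$ on $K$. Put $\Phi'(v)=c(\sum_iJ_i\Phi(v_i))$, and let $\nu'$ be the law of $\iota_i(a)$ for uniform $i\in I$ and $a\sim\nu$. This is a gadget.

Translating $v$ by $K^I$ does not change $\Delta=\Phi(v_i+a)+\Phi(v_i)$. So for uniform $v$, the sum $\sum_iJ_i\Phi(v_i)$ is uniform in $E$ and independent of $(i,\Delta)$. The new error is therefore $\Pr[c(e+J_i\Delta)\neq c(e)]$, where $e\in E$, $i$ and $\Delta$ are independent and $e$ is uniform.

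A \emph{round} consists of the following two compositions.

\emph{Quadratic step.} Take $E=K\times K$, with $K$ embedded as $\{0\}\times K$. Put $c(x,y)=y+Q(x)$, where $Q(x)=(x_2x_3,x_1x_3,x_1x_2)$. Note that $Q(x+a)+Q(x)+Q(a)=x\times a$, the cross product. So for each $\F_q$-line $\mathfrak l$, the set
\[
U_{\mathfrak l}=\{(a,Q(a)+w):a\in\mathfrak l,\ w\in\mathfrak l^\perp\}
\]
is an $\F_2$-subspace of size $q^3$. These subspaces span $E$. Let the $J_i$ range over all isomorphisms from $K$ onto them.

Adding $(a,Q(a)+w)$ changes $c(x,y)$ by $w+x\times a$. For uniform $x$, this is uniform in $\mathfrak l^\perp$ if $a\neq0$, and it equals $w$ if $a=0$. So a uniform nonzero element of $U_{\mathfrak l}$ leaves $c$ unchanged with probability $q^{-2}(q^3-q^2)/(q^3-1)=\theta$. Hence this step multiplies the error by $1-\theta$.

\emph{Linear step.} Take $E=K$, let $c$ be the identity, and let the $J_i$ range over all $\F_2$-automorphisms of $K$. This step does not change the error.

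\paragraph{Aligned characters.}
Let $Z\leq K$ have dimension $j\geq1$, and let $g:Z\to K$ be $\F_2$-linear. Consider the functional $(x,y)\mapsto\Tr(g(z)\cdot x+z\cdot y)$ for a nonzero $z\in Z$. It vanishes on $\{0\}\times\mathfrak l^\perp$ exactly when $\mathfrak l=\F_qz$. At $(uz,Q(uz))$, for $u\in\F_q$, its value is $\Tr(u^2((g(z)\cdot z)^2+z_1z_2z_3))$. So it vanishes on $U_{\mathfrak l}$ exactly when $\mathfrak l=\F_qz$ and
\[
(g(z)\cdot z)^2=z_1z_2z_3 .
\]
Call $z\neq0$ \emph{aligned} if this equation holds.

We claim that for uniform $Z$, with probability $1-O_j(1/q)$, no $g$ has more than $3j$ aligned elements. Choose $t_1,\dots,t_j\in K$ independently and uniformly. With probability $1-O_j(1/q)$ they are a basis of a uniform $Z$. Write $z(\epsilon)=\sum_i\epsilon_it_i$ for $\epsilon\in\F_2^j$. Alignment of $z(\epsilon)$ is the equation
\[
\sum_{i,l}g(t_i)_l^2\cdot\epsilon_i\,z_l(\epsilon)^2=z_1(\epsilon)z_2(\epsilon)z_3(\epsilon),
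\]
which is linear in the $3j$ unknowns $g(t_i)_l^2$.

Fix a set $\mathcal S$ of $3j+1$ nonzero vectors $\epsilon$. Treat the coordinates $t_{il}$ as indeterminates, and let $\mathbb L$ be the field generated by their squares. In $\mathbb L^{\mathcal S}$, let $W_1$, $W_2$ and $W_3$ be spanned by the functions $\epsilon_iz_l(\epsilon)^2$, $\epsilon_i\epsilon_{i'}$ and $\epsilon_i\epsilon_{i'}\epsilon_{i''}$ respectively. Then $W_1\leq W_2\leq W_3$.

If $W_1=W_3$, this space is closed under multiplication by every $\epsilon_i$. It then contains all nonconstant monomials, so it is all of $\mathbb L^{\mathcal S}$. This is impossible, as $\dim W_1\leq3j$. Hence some vector $(c_\epsilon)$, whose entries are polynomials in the $t_{il}^2$, is orthogonal to $W_1$ but not to $W_3$. The polynomial
\[
\sum_\epsilon c_\epsilon\,z_1(\epsilon)z_2(\epsilon)z_3(\epsilon)=\sum_{i,i',i''}t_{i1}t_{i'2}t_{i''3}\sum_\epsilon c_\epsilon\,\epsilon_i\epsilon_{i'}\epsilon_{i''}
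\]
is nonzero, because different terms on the right have different parities of exponents. It does not depend on $q$, and it vanishes at $(t_{il})$ whenever some $g$ aligns all of $\mathcal S$. The claim follows from the Schwartz-Zippel lemma and a union bound over $\mathcal S$.

In particular, for large $q$, the expectation over $Z$ of the largest possible number of aligned elements is at most $4j$.

\paragraph{Detection.}
Choose $\lambda>0$ with $e^{-\lambda}\leq p$, and then $\rho$ with $h_\rho\geq8(\lambda+1)$. Let $q$ be large enough that the last bound holds for all $j\leq\rho$. Start with $V=K$, with $\Phi$ the identity and $\nu$ uniform. We show by induction that, after $n$ rounds, every $G\leq V^*$ with $\dim(G|_K)=j\leq\rho$ detects the noise with probability at least
\[
\frac{h_j-4n\theta}{2h_\rho}.
\]
This is clear if $n=0$ or $j=0$. For the inductive step, pass to a subspace so that $G$ restricts injectively to $K$.

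Pull $G$ back along the random coordinate map of the linear step. Its restriction to $K$ becomes a uniform $j$-dimensional subspace $Z$. Its restriction to the space $E$ of the quadratic step is described by some $g:Z\to K$ as above.

Now pull back along the random coordinate map of the quadratic step, and let $\mathfrak l$ be the corresponding line. The restriction to $K$ has dimension $j-i$, where $2^i-1$ is the number of aligned elements in $\mathfrak l$. Since $1/(j-l)\leq2^l/j$ for $0\leq l<j$, we have $h_j-h_{j-i}\leq(2^i-1)/j$. Averaging over $\mathfrak l$ and $Z$ gives $\E[h_j-h_{j-i}]\leq4\theta$. The inductive hypothesis completes the step.

After $n=\lceil\lambda/\theta\rceil$ rounds, the error is at most $(1-\theta)^n\leq p$. Also $4n\theta\leq4(\lambda+1)\leq h_\rho/2$. So every $G$ with $\dim(G|_K)\geq\rho$ detects the noise with probability at least $1/4$. Since $\rho$ does not depend on $q$, this proves Lemma~\ref{lem:gadget}.\qed

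\end{document}
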